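\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{defn}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}

\title{Quantitative propagation of chaos for Vlasov equations
with strongly singular forces, without cut-off or noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract.}
We prove the propagation of chaos for deterministic particles interacting through
a force of size $1/|x|^\alpha$, without cut-off. The empirical measure converges
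uniformly in time, at the optimal rate $N^{-1/2d}$ in Wasserstein distance, and
the marginals converge in $L^1$ at a polynomial rate. In dimension three the result
holds for $\alpha<9-\sqrt{51}\approx1.858$, whereas the previous limit was about
$1.670$. In dimension $d\ge6$ it holds for all $\alpha<(d+1)/2$, a range known so
far only in the presence of noise. It includes the Coulomb force in dimension two,
but does not reach it in dimension three.

\section{Introduction}

\paragraph{The $N$ particle system.}
Let $d\ge2$. We write $Z_i=(X_i,V_i)\in\R^{2d}$ for the state of particle $i$,
and $Z=(Z_1,\dots,Z_N)$. We study Newton's equations in the mean-field scaling,
\begin{equation}\label{eq:ODE}
\dot X_i=V_i,\qquad \dot V_i=E^N_i:=\frac1N\sum_{j\ne i}F(X_i-X_j).
\end{equation}

\paragraph{The forces considered in this article.}
As in the work of Hauray and Jabin \cite{HJ15}, the kernel $F$ is $C^1$ outside
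the origin and satisfies
\[
(S^\alpha)\qquad\qquad |F(x)|\le\frac C{|x|^\alpha},\qquad
|\nabla F(x)|\le\frac C{|x|^{\alpha+1}}.
\]
We assume no sign, symmetry or potential structure. The Coulomb and gravitational
forces have $\alpha=d-1$. If the initial positions are distinct, \eqref{eq:ODE}
has a unique maximal solution without collisions. That this solution lives long
enough, with large probability, is part of our conclusion.

\paragraph{The Vlasov equation.}
The expected limit is
\begin{equation}\label{eq:vlasov}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad
E=F*\rho,\qquad \rho=\int f\,dv,\qquad f(0)=f^0 .
\end{equation}

\paragraph{Propagation of chaos.}
We draw $Z^0=Z(0)$ with the law $\PP=(f^0)^{\otimes N}$. One wants to show that
the empirical measure $\mu_N(t)=\frac1N\sum_i\delta_{Z_i(t)}$ approaches $f(t)$,
and that the law $f^N_k(t)$ of $(Z_1,\dots,Z_k)(t)$ approaches $f(t)^{\otimes k}$.
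Here $f^N_k(t)$ only counts the solutions which live until time $t$.

\paragraph{Previous results for smooth forces or with cut-off.}
The Lipschitz case is due to Braun and Hepp \cite{BH} and Dobrushin \cite{Do}.
For the Coulomb force in dimension three, Lazarovici and Pickl \cite{LP} allow a
cut-off at distance almost $N^{-1/3}$. Grass \cite{Gr} lowered it to almost
$N^{-7/18}$, and Feistl-Held and Pickl \cite{FP} to almost $N^{-5/12}$.

\paragraph{Previous results with noise.}
Nam and Nguyen \cite{NN} treat odd forces with $\alpha<(d+1)/2$, when the
velocities are subject to a diffusion with coefficient $N^{-\delta}$, $\delta<1$.
They obtain no rate, and they list quantitative estimates and the removal of the
noise in dimension three as open problems. With a fixed diffusion, Feng and Wang
\cite{FW} reach the repulsive Coulomb force in dimension three for short times.

\paragraph{Previous results without cut-off or noise.}
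Hauray and Jabin \cite{HJ07,HJ15} proved the mean-field limit for $\alpha<1$. For
$d\ge3$ and bounded, compactly supported $f^0$, they obtained the propagation of
chaos with any rate $N^{-\gamma/2d}$, $\gamma<1$. Grass \cite{Gr} extended
trajectorial methods to $\alpha\le4/3$ in dimension three. Jabin and Wang
\cite{JW} treated bounded forces by relative entropy. The duality method of
Bresch, Duerinckx and Jabin \cite{BDJ} covers $F\in L^2_{loc}$, hence $\alpha<d/2$.
To our knowledge the widest range is that of Duerinckx and Jabin \cite{DJ}. For
forces satisfying $(S^\alpha)$ it reads
\begin{equation}\label{eq:DJ}
\alpha<\frac d2+\frac{5d+4-\sqrt{(5d+4)^2-32d}}{16},
\end{equation}
and it contains the Coulomb force in dimension two. That work also identifies the
fluctuations at fixed times, but gives no rate for the marginals. For monokinetic
data, a different regime, the Coulomb case is settled in \cite{Se}.

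\paragraph{Organization of the paper.}
Section \ref{sec:main} states the results. Section \ref{sec:not} contains the
notation, three probabilistic lemmas, the key proposition and a sketch of the
argument. The proposition is proved in Section \ref{sec:key}, and the theorems in
Section \ref{sec:chaos}. Section \ref{sec:disc} discusses what separates our range
from the Coulomb force. The three lemmas are proved in the Appendix.

\section{Main results}\label{sec:main}

\subsection{The results without cut-off}
Define
\[
\alpha_2=2-\frac1{\sqrt2},\qquad
\alpha_d=3d-\sqrt{6d^2-d}\quad(d=3,4,5),\qquad
\alpha_d=\frac{d+1}2\quad(d\ge6).
\]
We assume that $f^0\in C^2(\R^{2d})$ is a probability density such that, for a
large enough $M$,
\[
(H_M)\qquad 1+|z|+|\nabla\log f^0|+|\nabla^2\log f^0|^{1/2}\le C\,(f^0)^{-1/M}
\quad\text{on }\{f^0>0\}.
\]
Gaussian densities satisfy this for every $M$. So do the compactly supported
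densities $f^0=h^M$ with $0\le h\in C^2_c$ and $M\ge2$.

\begin{defn}
A solution $f$ of \eqref{eq:vlasov} is regular on $[0,T]$ if $E$, $\nabla E$ and
$\nabla^2E$ are continuous and bounded on $[0,T]\times\R^d$, and $f$ is constant
along the characteristics.
\end{defn}

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $0\le\alpha<\alpha_d$. There is $M=M(d,\alpha)$ with the following
property. Assume that $F$ satisfies $(S^\alpha)$, that $f^0$ satisfies $(H_M)$, and
that $f$ is a regular solution on $[0,T]$. Then there are $s,C>0$ and, for each
$N\ge2$, a permutation invariant set $\Omega_N$ of initial configurations with
$\PP(\Omega_N)\ge1-CN^{-s}$, such that:
\begin{itemize}
\item[i)] on $\Omega_N$, the solution of \eqref{eq:ODE} exists on $[0,T]$ and has
no collision;
\item[ii)] on $\Omega_N$, in the Monge--Kantorovich--Wasserstein distance $W_1$,
\[
\sup_{t\le T}W_1\bigl(\mu_N(t),f(t)\bigr)\le C\,N^{-\frac1{2d}};
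\]
\item[iii)] for every $t\le T$ and every measurable $\phi\ge0$,
\[
\E\bigl[\one_{\Omega_N}\,\phi(Z(t))\bigr]\le N\int\phi\,f(t)^{\otimes N}.
\]
\end{itemize}
\end{theorem}

Point iii) gives the strong convergence of marginals of any order $k=o(N/\log N)$.

\begin{theorem}\label{thm:marg}
Under the same assumptions, for $1\le k\le N$,
\[
\sup_{t\le T}\bigl\|f^N_k(t)-f(t)^{\otimes k}\bigr\|_{L^1}
\le C\Bigl(N^{-s}+\sqrt{\frac{k\log N}N}\Bigr).
\]
\end{theorem}

\begin{remark}
The rate in ii) is optimal, since every measure carried by $N$ points is at
distance at least $cN^{-1/2d}$ from a given bounded density on $\R^{2d}$. The
exponent $s$ depends on $T$ and $f$, and we make no attempt to optimize it.
\end{remark}

\begin{remark}
For $d\ge3$ we have $\alpha_d<d-1$, so that $\nabla F\in L^1_{loc}$. If $f^0$ has
compact support, the bounded, compactly supported solution of
\cite[Proposition~2]{HJ15} is then regular for as long as it exists. Indeed a
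bounded $\rho$ makes $E$, and hence $f$, of class $C^1$, and then
$\nabla^2E=\nabla F*\nabla\rho$. For the Coulomb force in dimension two and
compactly supported $f^0$, regularity on every $[0,T]$ follows from \cite{UO} and
Schauder estimates.
\end{remark}

\paragraph{The improvements with respect to \cite{HJ15,DJ,NN}.}
The upper limits on $\alpha$ compare as follows, with decimals truncated.
\begin{center}
\begin{tabular}{l|ccccc}
 & $d=2$&$d=3$&$d=4$&$d=5$&$d\ge6$\\\hline
Hauray--Jabin \cite{HJ15}& --&$1$&$1$&$1$&$1$\\
Duerinckx--Jabin \eqref{eq:DJ}&$1.156$&$1.670$&$2.177$&$2.681$&$<d/2+1/5$\\
Theorem \ref{thm:main}&$1.292$&$1.858$&$2.408$&$2.958$&$(d+1)/2$
\end{tabular}
\end{center}
For $d\ge6$ we recover the whole range of exponents of \cite{NN} without noise. In
every dimension the result is quantitative and uniform in time. On the other hand,
we need more regularity on $f^0$ than \cite{HJ15}, as do \cite{BDJ,DJ,NN}. Moreover
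\cite{BDJ,DJ} only ask for integrability of $F$, and \cite{NN} needs no bound on
$\nabla F$, whereas we use both bounds in $(S^\alpha)$.

\subsection{Open problems}
The result one would like is Theorem \ref{thm:main} for $d=3$ and $\alpha=2$, that
is, the derivation of the Vlasov--Poisson system. We do not prove it, and we also
leave open the interval $9-\sqrt{51}\le\alpha<2$. Nothing in our argument suggests
that the statement fails there; see Section \ref{sec:disc}.

\section{Notation, useful results and sketch of the proof}\label{sec:not}

\subsection{Notation}
We use $(S^\alpha)$ only for $|x|\le1$, together with the boundedness of $F$ for
$|x|\ge1/2$. We may therefore increase $\alpha$, and we assume from now on that
$d/2<\alpha<\alpha_d$. We also assume that $N$ is large: for the other values, take
$\Omega_N=\emptyset$ and increase $C$.

\medskip\noindent{\bf $\bullet$ The exponents.}
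For $\delta\in(0,1/2)$ and $p\in(1,d/\alpha)$, so that $p<2$, put
\[
\beta=d+1-2\alpha-2\delta,\qquad\kappa=\frac\delta{2d},\qquad
\gamma=-\alpha+\frac{d-1}p+\beta\Bigl(1+\frac1p\Bigr).
\]
We fix $\delta$ so small, and $p$ so close to $d/\alpha$, that
\begin{gather}
0<\beta<1,\qquad
\frac3p-2<\min\Bigl\{0,\frac{(1+\kappa)\gamma}{d-\alpha}\Bigr\},\label{eq:P1}\\
d-1-\alpha+\beta(2-\alpha)>0\quad\text{if }\alpha<2.\label{eq:P2}
\end{gather}
To see that this is possible, set $\delta=0$ and $p=d/\alpha$. Then \eqref{eq:P1}
becomes
\[
\frac d2<\alpha<\frac{d+1}2,\qquad\alpha<\frac{2d}3,\qquad
\alpha^2-6d\alpha+3d^2+d>0.
\]
Condition \eqref{eq:P2} is automatic for $d\ge3$, and becomes
$2\alpha^2-8\alpha+7>0$ for $d=2$. All these inequalities hold for
$d/2<\alpha<\alpha_d$.

The exponent $\ep\in(0,\kappa/2]$ is small, depending on $(d,\alpha)$; it is fixed
in Section \ref{sec:T}. The number $M\ge2d+3$ and a small time $\tau_0\in(0,1]$ are
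fixed in Section \ref{sec:chaos}. We always assume
$\tau_0^2\|\nabla E\|_\infty\le1/2$. Constants $C$ may depend on
$d,\alpha,F,f,T,M,\tau_0$, but never on $N$, on the time, or on the scale $b$ used
below.

\medskip\noindent{\bf $\bullet$ The characteristics and the weight $\omega$.}
Let $\Phi_{s,t}(z)=(X_{s,t}(z),V_{s,t}(z))$ be the state at time $s$ of the
characteristic of \eqref{eq:vlasov} which passes through $z=(x,v)$ at time $t$.
This map sends $f(t)\,dz$ to $f(s)\,dz$. Its first and second derivatives are
bounded, and $|\nabla_vX_{s,t}|\le C|t-s|$.

The weight $\omega=f^{-1/M}$ is constant along characteristics and bounded from
below. Assumption $(H_M)$ propagates to
\begin{equation}\label{eq:omega}
1+|z|+|\nabla\log f|+|\nabla^2\log f|^{1/2}\le C\omega,\qquad
\omega^nf\le\frac C{(1+|z|)^{2d+1}}
\end{equation}
for $0\le n\le M-2d-1$. Hence, for $0\le\mu<d$ and uniformly in $z$,
\begin{equation}\label{eq:int}
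\int\bigl(1+|x-x'|^{-\mu}\bigr)\,\omega^2f(z')\,dz'\le C,\qquad
\int_{|x-x'|\le b}\bigl(1+|v-v'|^{-\mu}\bigr)\,\omega^2f(z')\,dz'\le Cb^d.
\end{equation}
We set $\bar F(x,x')=F(x-x')-E(x)$ and $\Gamma(x,x')=1+|x-x'|^{-\alpha}$. Thus
$|F(x-x')|+|E(x)|\le C\Gamma(x,x')$.

\medskip\noindent{\bf $\bullet$ Sums over pairs.}
Let $\PP_t=f(t)^{\otimes N}$. This is a reference measure, not the law of $Z(t)$.
For finite $n$, $\|\cdot\|_n$ is the $L^n$ norm for the product of the appropriate
number of copies of $f(t)$. For a kernel $h(z,z')$, let $P_1h$ and $P_2h$ be its
averages against $f(t)$ in $z$ and in $z'$ respectively. We put
\[
\Pi h=(1-P_1)(1-P_2)h,\qquad U(h)=\frac1N\sum_{i\ne j}\Pi h(z_i,z_j).
\]
A kernel is \emph{centered} if its average in each variable vanishes. We say that
$h$ is \emph{admissible of size $\sigma$} if
\[
\|h\|_2\le\sigma,\qquad\sup|h|\le CN^{1-2\kappa},\qquad
[h]:=\sup_z\int\bigl(|h(z,z')|+|h(z',z)|\bigr)\,\omega f(z')\,dz'\le CN^\ep.
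\]
This property is preserved by $\Pi$ and by the exchange of the two variables.

\subsection{Three estimates under the product measure}

\begin{lemma}\label{lem:Lp}
If $h$ is a centered kernel of $n\le3$ variables, then
\[
\Bigl\|\sum_{i_1,\dots,i_n\ \mathrm{distinct}}h(z_{i_1},\dots,z_{i_n})\Bigr\|_p
\le CN^{n/p}\|h\|_p.
\]
For any kernel $h$ of two variables,
\[
\Bigl\|\frac1{N^2}\sum_{i\ne j}\bigl(h(z_i,z_j)-P_1P_2h\bigr)\Bigr\|_1
\le C\min\bigl\{\|h\|_1,\,N^{1/p-1}\|h\|_p\bigr\}.
\]
\end{lemma}

\begin{lemma}\label{lem:tail}
There is a universal constant $L$ such that, if $h$ is admissible of size
$\sigma>0$ and $N$ is large,
\[
\PP_t\bigl(|U(h)|\ge y\bigr)\le L\,e^{-y/(L\sigma)}\quad\text{for }0\le y\le\log^2N,
\qquad\text{and}\qquad\|U(h)\|_4\le C.
\]
\end{lemma}

\begin{lemma}\label{lem:W1}
If $\ep(M-2d-2)\ge1$, there is $C_0\ge1$ such that, for $N$ large,
\[
\PP_t\Bigl(\max_i\omega(t,z_i)\le N^\ep,\quad
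W_1\Bigl(\frac1N\sum_i\delta_{z_i},f(t)\Bigr)\ge\frac{C_0}2N^{-\frac1{2d}}\Bigr)
\le e^{-N^{1/4}}.
\]
\end{lemma}

\subsection{The key proposition and a sketch of the proof}

\begin{prop}\label{prop:key}
There are functions $\cG_t=U(g_t)$, $\cQ_t=U(q_t)$ and $\cR_t\ge0$ on $\R^{2dN}$,
symmetric in the particles, with the following properties.
\begin{itemize}
\item[a)] We have $g_0=0$. The kernel $g_t$ is admissible of size
$C_1\sqrt{\tau_0}$, where $C_1$ does not depend on $\tau_0$. The kernel $q_t$ is
admissible of size $C$. Finally $\|\cR_t\|_1\le CN^{-c}$, with
$c=c(d,\alpha)\in(0,1)$.
\item[b)] Along a solution of \eqref{eq:ODE}, as long as
$\max_i\omega(t,Z_i)\le N^\ep$,
\[
\Bigl|\frac d{dt}\Bigl(\sum_i\log f(t,Z_i)-\cG_t(Z)\Bigr)\Bigr|
\le C+|\cQ_t(Z)|+\cR_t(Z).
\]
\item[c)] Along a solution,
$\bigl|\frac d{dt}\cG_t(Z)\bigr|\le CN^{m_0}\bigl(1+\max_i|E^N_i|\bigr)$, with
$m_0=m_0(d,\alpha)$.
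\end{itemize}
\end{prop}

Here is the idea. The $N$ particle density is constant along trajectories. Its
ratio to $f^{\otimes N}$ is therefore governed by the time integral of
\begin{equation}\label{eq:S}
\frac d{dt}\sum_i\log f(t,Z_i)
=\sum_i\bigl(E^N_i-E(X_i)\bigr)\cdot\nabla_v\log f(t,Z_i).
\end{equation}
This is the quantity estimated in \cite{JW} and tested against the dual solution in
\cite{BDJ}. For $\alpha>d/2$ it is large at any given time, because of the closest
pairs. We split the force according to the distance $b$ between the particles.
\begin{itemize}
\item Below the distance $b_*\approx N^{-1/(d-\alpha)}$, the contribution to
\eqref{eq:S} is small in $L^1$.
\item Above $b_*$, the contribution has $L^2$ norm $b^{d/2-\alpha}$. An encounter
lasts a time of order $b$. So averaging along the characteristics over a time
$\tau$ gains a factor $\sqrt{b/\tau}$, and the choice $\tau\approx b^\beta$ makes
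the scales summable. The corrector $\cG$ is what replaces each contribution by its
average.
\item The corrector follows the mean field, while the particles follow the true
force. The resulting error is a sum over triples of particles. We estimate it in
$L^p$, with $p$ close to $d/\alpha$ and thus smaller than $2$. This is the step
which determines $\alpha_d$ for $d=3,4,5$.
\end{itemize}
Every term in Proposition \ref{prop:key} is an explicit function of the current
configuration. A stopping time argument then lets us estimate these terms under
$\PP_t$. We never compare two trajectories of the particle system.

Several ingredients are borrowed. Averaging the force over short times goes back to
\cite{HJ07,HJ15}. The gain of half a derivative from transport underlies the
velocity averaging in \cite{DJ}, and the Morawetz and Dyson series estimates in
\cite{NN}. Correctors are a classical device in averaging problems \cite{PSV}.
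What is new here is their use along trajectories, with an averaging time adapted to
each scale and an error estimate below $L^2$.

\section{Proof of Proposition \ref{prop:key}}\label{sec:key}

\subsection{Definition of the corrector}
Fix a smooth function $\chi$ with values in $[0,1]$, equal to $1$ on $[0,1/2]$ and
to $0$ on $[1,\infty)$. Let
\[
a=\chi\Bigl(\frac\omega{2N^\ep}\Bigr)\nabla_v\log f,\qquad
u(t,z,z')=F(x-x')\cdot a(t,z).
\]
The function $a$ is $C^1$ in $z$ and equals $\nabla_v\log f$ where $\omega\le N^\ep$.
By \eqref{eq:omega},
\[
|a|\le C\bar\omega,\qquad|\nabla a|\le C\bar\omega^2,\qquad
\text{where }\bar\omega:=\omega\one_{\omega\le2N^\ep}.
\]
Since $af$ is the $v$-gradient of a compactly supported function of the form
$\Psi(f)$, we have $\int af\,dv=0$. Therefore $P_1u=0$ and
$\Pi u=\bar F(x,x')\cdot a(z)$.

The letter $b$ always stands for a dyadic number $2^{-n}\le1$. We write
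$F=F_\infty+\sum_bF_b$, where
\[
F_\infty=\bigl(1-\chi(|x|)\bigr)F,\qquad
F_b=\bigl(\chi(|x|/b)-\chi(2|x|/b)\bigr)F.
\]
The kernel $F_\infty$ is bounded. The kernel $F_b$ is supported in $|x|\le b$, and
$|F_b|+b|\nabla F_b|\le Cb^{-\alpha}$. Define
\[
b_*=N^{-\frac{1+\kappa}{d-\alpha}},\qquad\tau_b=\tau_0b^\beta,\qquad
w_b=\Bigl(\frac{b_*}b\Bigr)^{1-\alpha/d},\qquad
\langle w\rangle_b=\Bigl(|w|^2+\frac{b^2}{\tau_b^2}\Bigr)^{1/2}.
\]
For $b\ge b_*$ we remove the slowest encounters, by setting
\[
u_b=F_b(x-x')\cdot a(t,z)\,
\Bigl(1-\chi\Bigl(\frac{\langle v-v'\rangle_b}{w_b}\Bigr)\Bigr).
\]
Below, $\sum_b$ runs over $b_*\le b\le1$ unless stated otherwise, and has at most
$C\log N$ terms. With $u_\infty=F_\infty(x-x')\cdot a(t,z)$, we define $u_{\rm r}$ by
\[
u=u_\infty+\sum_bu_b+u_{\rm r}.
\]
By \eqref{eq:int} and the definitions of $w_b$ and $b_*$,
\begin{equation}\label{eq:rest}
\|U(u_{\rm r})\|_1\le4N\|u_{\rm r}\|_1
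\le CN\Bigl(\sum_{b<b_*}b^{d-\alpha}+\sum_{b\ge b_*}b^{d-\alpha}w_b^d\Bigr)
\le CN^{-\kappa}\log N.
\end{equation}

For fixed $(t,z,z')$, write $z_s=\Phi_{s,t}(z)$ and $z'_s=\Phi_{s,t}(z')$. For a
time dependent kernel $\phi$, let
\[
I_b\phi(t,z,z')=\int_{(t-\tau_b)_+}^t\phi(s,z_s,z'_s)\,ds.
\]
The corrector and the averaged kernel at scale $b$ are
\[
g_b=\int_{(t-\tau_b)_+}^t\Bigl(1-\frac{t-s}{\tau_b}\Bigr)u_b(s,z_s,z'_s)\,ds,
\qquad q_b=\frac1{\tau_b}I_bu_b.
\]
We set $g=\sum_bg_b$ and $\cG_t=U(g_t)$. Clearly $g=0$ at $t=0$.

\subsection{The quantities to control}
The derivative of $g_b$ along a pair of characteristics is $u_b-q_b$. This
differentiation commutes with $\Pi$, because the flow transports $f$. Hence, along
a solution of \eqref{eq:ODE},
\begin{equation}\label{eq:dG}
\frac d{dt}\cG_t(Z)=\sum_bU(u_b-q_b)+\cT,\qquad
\cT:=\sum_i\bigl(E^N_i-E(X_i)\bigr)\cdot\nabla_{v_i}\cG_t.
\end{equation}
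We also have
\begin{equation}\label{eq:fluct}
E^N_i-E(X_i)=\frac1N\sum_{k\ne i}\bar F(X_i,X_k)-\frac1NE(X_i).
\end{equation}
So, when $\max_i\omega(t,Z_i)\le N^\ep$, the right side of \eqref{eq:S} equals
$U(u)-\cR^0$, where $\cR^0=\frac1N\sum_iE(X_i)\cdot a(Z_i)$. The terms of $\cR^0$
are independent and centered under $\PP_t$, so that $\|\cR^0\|_1\le CN^{-1/2}$.
Subtracting \eqref{eq:dG}, we obtain
\begin{equation}\label{eq:identity}
\frac d{dt}\Bigl(\sum_i\log f(t,Z_i)-\cG_t(Z)\Bigr)
=U\Bigl(u_\infty+\sum_bq_b\Bigr)+U(u_{\rm r})-\cR^0-\cT.
\end{equation}
It remains to estimate $g_b$, $q_b$ and $\cT$.

\subsection{Averages along the characteristics}

\begin{lemma}\label{lem:av}
Let $\phi(s,z,z')$ be supported in $|x-x'|\le b$. The constants below do not depend
on $\tau_0$.
\begin{itemize}
\item[i)] For $1\le n\le2$,
\[
\|I_b\phi\|_n^n\le C\tau_b\sup_s\iint|\phi(s,z,z')|^n
\Bigl(\frac b{|v-v'|}\Bigr)^{n-1}f(s,z)f(s,z')\,dz\,dz'.
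\]
\item[ii)] If $\phi$ is also supported in $\langle v-v'\rangle_b\ge w_b/2$, then
$|I_b\phi|\le C(b/w_b)\sup|\phi|$.
\item[iii)] If $0<r=t-s\le\tau_0$ and $0\le\mu\le\alpha$, then for all $z$ and $v'$,
\[
\int_{|x'-x|\le b}\Gamma\bigl(X_{t,s}(z),X_{t,s}(x',v')\bigr)\,dx'
\le Cb^{d-\alpha+\mu}\,r^{-\mu}\bigl(1+|v-v'|^{-\mu}\bigr).
\]
\end{itemize}
\end{lemma}

\begin{proof}
The relative position $y$ of two characteristics satisfies
$|\ddot y|\le\|\nabla E\|_\infty|y|$. Suppose that $|y(s)|\le b$ and
$|\dot y(s)|=w$, and let $r=|s'-s|\le\tau_0$. By Taylor's formula and
$\tau_0^2\|\nabla E\|_\infty\le1/2$, the maximum of $|y|$ between $s$ and $s'$ is at
most $2(b+rw)$. A second use of the formula gives
\begin{equation}\label{eq:line}
\tfrac12rw-\tfrac32b\le|y(s')|\le2(b+rw).
\end{equation}
Let $\mathcal S$ be the set of times in $[(t-\tau_b)_+,t]$ at which $|y|\le b$. By
\eqref{eq:line}, for every $s\in\mathcal S$,
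\[
|\mathcal S|\le\min\Bigl\{\tau_b,\frac{10b}{|\dot y(s)|}\Bigr\}
\le\frac{11b}{\langle\dot y(s)\rangle_b}.
\]
This proves ii). By H\"older's inequality,
$|I_b\phi|^n\le I_b\bigl(|\phi|^n(10b/|v-v'|)^{n-1}\bigr)$. Integrating, and using
that the flow transports $f$, gives i).

For iii), let $w=|v-v'|$. We claim that the integral is at most
$Cb^d\bigl(1+(b+rw)^{-\alpha}\bigr)$. If $rw\ge6b$, this follows from the lower
bound in \eqref{eq:line}. If $rw\le6b$, the two positions at time $t$ are within
$14b$ of each other. Moreover $|\nabla_{x'}X_{t,s}-\mathrm{Id}|\le1/2$, so we can
use $X_{t,s}(x',v')$ as the variable of integration. The integral is then at most
$Cb^{d-\alpha}$, which proves the claim. Finally
$(b+rw)^{-\alpha}\le b^{\mu-\alpha}(rw)^{-\mu}$ and $1\le b^{\mu-\alpha}r^{-\mu}$.
\end{proof}

\subsection{The bounds for $g_b$ and $q_b$}
Let $\bar q_b=\tau_b^{-1}I_b|u_b|$, so that $|q_b|\le\bar q_b$ and
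$|g_b|\le\tau_b\bar q_b$.

Lemma \ref{lem:av} i) with $n=2$, together with \eqref{eq:int} for $\mu=1$, gives
\[
\|\bar q_b\|_2^2\le C\tau_b^{-1}b^{d+1-2\alpha}=C\tau_0^{-1}b^{2\delta},
\]
where $C$ does not depend on $\tau_0$. Next, Lemma \ref{lem:av} ii) gives
\[
\bar q_b\le CN^\ep\,\frac{b^{1-\alpha-\beta}}{w_b}
=CN^\ep\,\frac{b^{\alpha-d+2\delta}}{w_b}.
\]
The last fraction is a power of $b$ times a constant, so it is largest at $b=b_*$ or
at $b=1$. At $b=b_*$ it equals $N^{1+\kappa}b_*^{2\delta}\le N^{1-3\kappa}$, because
$b_*\le N^{-1/d}$. At $b=1$ it equals $N^{(1+\kappa)/d}\le N^{1-3\kappa}$, because
$\kappa\le1/8$. Finally, the flow preserves $\omega$ and $f$, so \eqref{eq:int}
gives $[\bar q_b]\le CN^\ep b^{d-\alpha}$.

We sum these three bounds over $b$, recalling that $\ep\le\kappa/2$ and
$\tau_b\le\tau_0$. This shows that
\begin{equation}\label{eq:adm}
g\text{ is admissible of size }C_1\sqrt{\tau_0},\qquad
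u_\infty+\sum_bq_b\text{ is admissible of size }C.
\end{equation}

\begin{lemma}\label{lem:grad}
There is $c_0=c_0(d,\alpha)>0$ such that
\[
\sup|\nabla_{v,v'}g_b|\le CN^{2\ep}b^{-\alpha-1},\qquad
\|\nabla_{v,v'}g_b\|_p\le CN^{2\ep}b^\gamma,\qquad
\bigl\|\Gamma\,\nabla_{v,v'}g_b\bigr\|_1\le Cb^{c_0}.
\]
\end{lemma}

\begin{proof}
The gradient of the velocity cut-off in $u_b$ is at most $C/\langle v-v'\rangle_b$.
Since $|\nabla_vX_{s,t}|\le C(t-s)$, the chain rule gives
\begin{equation}\label{eq:grad}
|\nabla_{v,v'}g_b|\le Cb^{-\alpha}\int_{(t-\tau_b)_+}^t
\Bigl(\frac{t-s}b+1+\frac1{\langle v_s-v'_s\rangle_b}\Bigr)
\bar\omega(s,z_s)^2\,\one_{|x_s-x'_s|\le b}\,ds.
\end{equation}
The bracket is at most $C\tau_b/b$, because $\beta<1$. Hence
\[
|\nabla_{v,v'}g_b|\le CN^{2\ep}\tau_b\,b^{-\alpha-1}\,I_b\one_{|x-x'|\le b}.
\]
The first bound follows at once. By Lemma \ref{lem:av} i) and \eqref{eq:int},
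$\|I_b\one_{|x-x'|\le b}\|_p^p\le C\tau_bb^{d+p-1}$, which yields the second one.

For the third bound, multiply \eqref{eq:grad} by $\Gamma(x,x')f(t,z)f(t,z')$,
integrate, and take $(z_s,z'_s)$ as new variables. Bound $f(s,z')$ by
$C(1+|v'|)^{-2d-1}$. Integrate first in $x'$ with Lemma \ref{lem:av} iii), then in
$v'$, and last in $z$ with \eqref{eq:omega}. We choose $\mu$ separately for the
different terms of the bracket.

For the last two terms we take $\mu=1-\delta$. The singularity in velocity is at
worst $|v-v'|^{-2+\delta}$, which is integrable. The contribution is at most
\[
Cb^{-\alpha}\,b^{d-\alpha+1-\delta}\int_0^{\tau_b}r^{\delta-1}\,dr\le Cb^{\beta+\delta}.
\]
For the first term and any $\mu<2$ with $\mu\le\alpha$, the contribution is at most
\[
Cb^{-\alpha-1}\,b^{d-\alpha+\mu}\int_0^{\tau_b}r^{1-\mu}\,dr
\le Cb^{d-1-2\alpha+\mu+\beta(2-\mu)}.
\]
If $\alpha\ge2$ we take $\mu=2-\delta$, and the exponent is at least $\beta+\delta$.
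If $\alpha<2$ we take $\mu=\alpha$, and the exponent is positive by \eqref{eq:P2}.
\end{proof}

\subsection{The bound for $\cT$}\label{sec:T}
Let $G(z,z')=\Pi g(z,z')+\Pi g(z',z)$ and $H=\nabla_vG$. Then
$\nabla_{v_i}\cG=\frac1N\sum_{j\ne i}H(z_i,z_j)$, and
\[
H=\sum_bH_b,\qquad H_b=(1-P_2)\nabla_v\bigl(g_b(z,z')+g_b(z',z)\bigr).
\]
Each $H_b$ satisfies the three bounds of Lemma \ref{lem:grad}. For the third one we
use that $\Gamma\ge1$ is symmetric and that $P_2\Gamma\le C$. Define
\begin{align*}
J(z',z'')&=\int\bar F(x,x'')\cdot H(z,z')\,f(z)\,dz,\\
K(z,z',z'')&=\bar F(x,x'')\cdot H(z,z')-J(z',z''),\\
D(z,z')&=\bigl(F(x-x')-2E(x)\bigr)\cdot H(z,z').
\end{align*}
Since $P_2\bar F=0$ and $P_2H=0$, the kernels $J$ and $K$ are centered. We insert
\eqref{eq:fluct} in the definition of $\cT$ and separate the terms with $k=j$. This
gives
\begin{equation}\label{eq:Tsplit}
\cT=\frac1{N^2}\sum_{i,j,k\ \mathrm{distinct}}K(z_i,z_j,z_k)
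+\frac{N-2}N\,U(J)+\frac1{N^2}\sum_{i\ne j}D(z_i,z_j).
\end{equation}

\medskip\noindent{\sl Step 1: the sum over triples.}
Since $\alpha p<d$, estimate \eqref{eq:int} gives $\|K\|_p\le C\|H\|_p$. By Lemmas
\ref{lem:Lp} and \ref{lem:grad}, the first term of \eqref{eq:Tsplit} has $L^1$ norm
at most
\[
CN^{\frac3p-2+2\ep}\sum_bb^\gamma
\le CN^{\frac3p-2+2\ep}\Bigl(1+N^{-\frac{(1+\kappa)\gamma}{d-\alpha}}\Bigr)\log N.
\]
By \eqref{eq:P1}, this is bounded by a negative power of $N$ if $\ep$ is small
enough. We fix such an $\ep$, small enough that also $\eta:=1-1/p-2\ep>0$.

\medskip\noindent{\sl Step 2: the kernel $J$.}
An integration by parts in $v$ gives
\[
|J(z',z'')|=\Bigl|\int\bar F(x,x'')\cdot\nabla_vf(z)\,G(z,z')\,dz\Bigr|
\le C\int\Gamma(x,x'')\,|G(z,z')|\,\omega f(z)\,dz.
\]
By \eqref{eq:int}, we deduce that $\sup|J|\le C\sup|G|$ and $[J]\le C[G]$. The
Cauchy--Schwarz inequality and \eqref{eq:int} also give
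\[
J(z',z'')^2\le C\int\Gamma(x,x'')\,G(z,z')^2f(z)\,dz,
\]
whence $\|J\|_2\le C\|G\|_2$. By \eqref{eq:adm}, $J$ is admissible of size $C$.

\medskip\noindent{\sl Step 3: the kernel $D$.}
Write $D=\sum_bD_b$, following the decomposition of $H$. We have
$|D_b|\le C\Gamma|H_b|$ and $\|\Gamma\|_p\le C$. So Lemma \ref{lem:grad} gives
\[
\|D_b\|_1\le Cb^{c_0},\qquad\|D_b\|_p\le CN^{2\ep}b^{-\alpha-1}.
\]
In particular the mean of the last term of \eqref{eq:Tsplit} is bounded by $C$. By
Lemma \ref{lem:Lp}, the deviation of this term from its mean has $L^1$ norm at most
\[
C\sum_b\min\bigl\{b^{c_0},\,N^{-\eta}b^{-\alpha-1}\bigr\}.
\]
Splitting the sum at $b=N^{-\eta/(2\alpha+2)}$ shows that this is again bounded by a
negative power of $N$.

\subsection{Conclusion of the proof of Proposition \ref{prop:key}}
We take
\[
q=u_\infty+\sum_bq_b-\frac{N-2}N\,J.
\]
We let $\cR$ be the sum of the absolute values of four terms: $U(u_{\rm r})$,
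$\cR^0$, the first term of \eqref{eq:Tsplit}, and the deviation of the last term of
\eqref{eq:Tsplit} from its mean. Point a) follows from \eqref{eq:rest},
\eqref{eq:adm} and Steps 1 to 3. Point b) follows from \eqref{eq:identity} and
\eqref{eq:Tsplit}. Point c) follows from \eqref{eq:dG}, since $u_b$, $q_b$ and $H_b$
are all bounded by $CN^{2\ep}b_*^{-\alpha-1}$.\qed

\section{From Proposition \ref{prop:key} to the propagation of chaos}\label{sec:chaos}

\subsection{The stopped dynamics}
Let $\lambda=\frac c4\log N$, with $c$ from Proposition \ref{prop:key}. Let $\cD_t$
be the set of configurations such that
\begin{equation}\label{eq:domain}
\begin{gathered}
\min_{i\ne j}|x_i-x_j|>N^{-4},\qquad\max_i\omega(t,z_i)<N^\ep,\\
|\cG_t|<\lambda,\qquad
W_1\Bigl(\frac1N\sum_i\delta_{z_i},f(t)\Bigr)<C_0N^{-\frac1{2d}}.
\end{gathered}
\end{equation}
On $\cD_t$ we have $|z_i|\le CN^\ep$ and $|E^N_i|\le CN^{4\alpha}$. In particular, a
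solution cannot cease to exist while it stays in these sets.

For each inequality in \eqref{eq:domain}, we call its \emph{margin} the set of
configurations in $\cD_t$ for which the quantity is within a factor $2$ of the
threshold. Since $|V_i|\le CN^\ep$, a solution needs a time at least
$N^{-4-\ep}/C$ to cross the first margin. To cross any of the other three it needs a
time at least $N^{-m}$, for some $m=m(d,\alpha)$. This follows from the bounds on
$z_i$ and $E^N_i$, used with \eqref{eq:omega} for $\log\omega$, and with Proposition
\ref{prop:key} c) for $\cG$.

We now fix $M$ such that $\ep(M-2d-2)\ge m+3$. We fix $\tau_0$ so small that
\begin{equation}\label{eq:tau0}
LC_1\sqrt{\tau_0}\le\frac c{8(m+2)}.
\end{equation}
Let $\sigma$ be a constant such that $q_t$ is admissible of size $\sigma$, and put
\[
\nu=16L\sigma,\qquad\ell(t)=\lambda e^{\nu(t-T)},\qquad s=\frac c4e^{-\nu T}.
\]
Thus $\ell\le\lambda$ on $[0,T]$ and $e^{-\ell(0)}=N^{-s}$.

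Along a solution, define $\Lambda_t=\sum_i\log f(t,Z_i(t))-\cG_t(Z(t))$ and
$A_t=\Lambda_0-\Lambda_t$. Let $\Omega(t)$ be the set of initial configurations for
which the solution exists on $[0,t]$ and satisfies $Z(r)\in\cD_r$ and $A_r<\ell(r)$
for all $r\le t$. We set $\Omega_N=\Omega(T)$.

Since $\cG_0=0$, we have on $\Omega(t)$ the identity
\[
(f^0)^{\otimes N}(Z^0)=e^{A_t-\cG_t(Z(t))}\,f(t)^{\otimes N}(Z(t)).
\]
The vector field of \eqref{eq:ODE} is $C^1$ and divergence free away from
collisions. So $Z^0\mapsto Z(t)$ is injective and volume preserving on $\Omega(t)$.
Therefore, for every $\phi\ge0$,
\begin{equation}\label{eq:compare}
\E\bigl[\one_{\Omega(t)}\,\phi(Z(t))\bigr]
\le e^{\ell(t)}\int_{\cD_t}\phi\,e^{|\cG_t|}\,d\PP_t
\le N^{c/2}\int_{\cD_t}\phi\,d\PP_t.
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}
Points i) and ii) hold by the definition of $\Omega_N$, and iii) follows from
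\eqref{eq:compare}. It remains to bound $\PP(\Omega_N^c)$. Outside $\Omega_N$, either
$Z^0\notin\cD_0$, or there is a first time $\theta\le T$ at which the solution
reaches one of the thresholds in \eqref{eq:domain}, or at which
$A_\theta=\ell(\theta)$.

\medskip\noindent{\sl Step 1: the thresholds in \eqref{eq:domain}.}
Since $\rho$ is bounded,
\[
\PP_t\Bigl(\min_{i\ne j}|x_i-x_j|\le2N^{-4}\Bigr)\le CN^{2-4d}\le CN^{-6}.
\]
By \eqref{eq:omega} and the choice of $M$, and by Lemma \ref{lem:tail} and
\eqref{eq:tau0},
\[
\PP_t\Bigl(\max_i\omega(t,z_i)\ge\frac{N^\ep}2\Bigr)
+\PP_t\Bigl(|\cG_t|\ge\frac\lambda2\Bigr)\le CN^{-m-2}.
\]
Lemma \ref{lem:W1} controls the last margin. Taking $t=0$, we see that, with
probability at least $1-CN^{-2}$, the configuration $Z^0$ lies in $\cD_0$ and in
none of the margins.

A solution which starts in this way and reaches a threshold at time $\theta$ has
crossed the corresponding margin before $\theta$. By \eqref{eq:compare}, the
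expected time spent in a margin before $\theta$ is at most $TN^{c/2}$ times the
largest $\PP_t$-measure of that margin. By Markov's inequality, the probability of
such a crossing is at most
\[
CN^{c/2}\bigl(N^{4+\ep}N^{-6}+N^mN^{-m-2}\bigr)\le CN^{-1}.
\]

\medskip\noindent{\sl Step 2: the threshold $\ell$.}
Let $\cQ^>_t=|\cQ_t|\,\one_{|\cQ_t|>\nu\ell(t)/2}$. Since $\ell(0)\to\infty$,
Proposition \ref{prop:key} b) shows that, for $N$ large and $t<\theta$,
\[
\dot A_t\le\nu\ell(t)+\cQ^>_t+\cR_t=\ell'(t)+\cQ^>_t+\cR_t.
\]
If $A_\theta=\ell(\theta)$, it follows that
$\int_0^\theta(\cQ^>_t+\cR_t)\,dt\ge\ell(0)\ge1$. The probability of this event is
at most
\[
\int_0^T\E\bigl[\one_{\Omega(t)}\,(\cQ^>_t+\cR_t)(Z(t))\bigr]\,dt.
\]
By \eqref{eq:compare}, the term $\cR_t$ contributes at most $CN^{-c/2}$.

For the other term, Lemma \ref{lem:tail} and \eqref{eq:tau0} give
$\PP_t(|\cG_t|\ge y)\le Le^{-4y}$ for $y\le\lambda$. Hence
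$\|e^{|\cG_t|}\one_{\cD_t}\|_2\le C$. By \eqref{eq:compare}, H\"older's inequality,
Lemma \ref{lem:tail} and the choice of $\nu$,
\[
\E\bigl[\one_{\Omega(t)}\,\cQ^>_t(Z(t))\bigr]
\le Ce^{\ell(t)}\,\|\cQ_t\|_4\,
\PP_t\Bigl(|\cQ_t|>\frac{\nu\ell(t)}2\Bigr)^{1/4}
\le Ce^{-\ell(t)}\le CN^{-s}.
\]
Adding the two steps gives $\PP(\Omega_N^c)\le CN^{-s}$.\qed

\subsection{From Theorem \ref{thm:main} to Theorem \ref{thm:marg}}
Let $\tilde f^N$ be the law of $Z(t)$ conditioned on $\Omega_N$, and $\tilde f^N_k$
its marginals. This law is symmetric, and
$\|f^N_k(t)-\tilde f^N_k\|_{L^1}\le2\PP(\Omega_N^c)$. By iii), for $N$ large,
$\tilde f^N\le2Nf(t)^{\otimes N}$. Its relative entropy with respect to
$f(t)^{\otimes N}$ is thus at most $\log(2N)$.

Relative entropy with respect to a product measure is superadditive. Using
$\lfloor N/k\rfloor\ge N/2k$ disjoint blocks of $k$ particles, we get
\[
\int\tilde f^N_k\log\frac{\tilde f^N_k}{f(t)^{\otimes k}}\le\frac{2k}N\log(2N).
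\]
Pinsker's inequality concludes the proof.\qed

\section{Related discussions}\label{sec:disc}
This section is heuristic and is not used in the proofs.

\paragraph{The threshold $(d+1)/2$.}
In a unit of time there are about $N^2b^{d-1}$ encounters at distance $b$, and each
changes the velocities by about $b^{1-\alpha}/N$. The closest encounter thus gives a
small deflection exactly when $\alpha<(d+1)/2$. At this exponent, deflections of
order one begin to occur. At the same time the sum $\sum_bb^{d+1-2\alpha}$ of the
squared deflections, which is what bounds $\|g\|_2$, begins to diverge. In dimension
three this is the Coulomb exponent. For $d\ge6$ our method therefore works as long
as all encounters are weak.

\paragraph{The restriction in low dimension.}
The corrector recognizes a past encounter by tracing two particles back along the
mean field. This is accurate only while the fluctuations of the force displace them
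by less than $b$. In dimension three, as $\alpha$ approaches $2$, one would need to
resolve distances close to $N^{-1}$ for times close to $1$. The fluctuations
displace a particle by about $N^{-1/2}$ over such times. To go much further along
these lines, the corrector would have to include the effect of the other particles
non-perturbatively. We have not been able to carry this out.

\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{lem:Lp}}
We use the inequality of von Bahr and Esseen \cite{vBE}: martingale differences
satisfy $\E|\sum_kd_k|^p\le2\sum_k\E|d_k|^p$ for $1\le p\le2$.

Split the sum according to the $n!$ possible orderings of the indices. For each
ordering, group the terms according to their largest index. Since $h$ is centered,
the groups are martingale differences. Once the variable with the largest index is
frozen, each group is a sum of the same type with $n-1$ variables. By induction, the
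$p$-th moment for one ordering is at most $(2N)^n\|h\|_p^p$.

For the second estimate, the bound by $\|h\|_1$ is the triangle inequality. For the
other bound, apply the first estimate to the three terms of
\[
h-P_1P_2h=\Pi h+(P_1h-P_1P_2h)+(P_2h-P_1P_2h).
\]
The first is a centered kernel of two variables, and the other two are centered
functions of one variable.\qed

\subsection{Proof of Lemma \ref{lem:tail}}
We use the inequality of Gin\'e, Lata\l a and Zinn \cite[Section~3]{GLZ}, combined
with the decoupling theorem of \cite{dPM}. Let $k$ be a bounded, symmetric and
centered kernel, and put
\[
A=\frac1N\sup|k|,\qquad B^2=\frac1N\sup_z\int k(z,z')^2f(z')\,dz'.
\]
Then, for a universal constant $L$ and all $y\ge0$,
\[
\PP_t\Bigl(\Bigl|\frac1N\sum_{i\ne j}k(z_i,z_j)\Bigr|\ge y\Bigr)
\le L\exp\Bigl(-\frac1L\min\Bigl\{\frac y{\|k\|_2},\
\Bigl(\frac yB\Bigr)^{2/3},\ \Bigl(\frac yA\Bigr)^{1/2}\Bigr\}\Bigr).
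\]
Here we have bounded the operator norm which appears in \cite{GLZ} by $\|k\|_2$, and
absorbed the Gaussian regime into $L$.

Take for $k$ the symmetrization of $\Pi h$. Then $\|k\|_2\le\sigma$,
$A\le CN^{-2\kappa}$ and $B^2\le CN^{-2\kappa+\ep}\le CN^{-\kappa}$. For
$y\le\log^2N$ and $N$ large, the minimum is therefore at least $y/\sigma$. The bound
on the fourth moment follows, since $|U(h)|\le CN^2$ everywhere.\qed

\subsection{Proof of Lemma \ref{lem:W1}}
Let $\pi$ be the projection onto the ball of radius $R=CN^\ep$. By \eqref{eq:omega}
we may choose $C$ so that this ball contains $\{\omega\le N^\ep\}$. It is then
enough to study $Y=W_1\bigl(\frac1N\sum_i\delta_{\pi z_i},f(t)\bigr)$.

For a probability measure on $\R^{2d}$, $2d>2$, with a finite second moment, the
expected $W_1$ distance to the empirical measure of $N$ independent samples is at
most $CN^{-1/2d}$ \cite[Theorem~1]{FG}. Moreover, by \eqref{eq:omega},
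\[
\int|z-\pi z|\,f\,dz\le CR^{-(M-2d-2)}\le\frac CN.
\]
So the mean of $Y$ is at most $CN^{-1/2d}$. Changing one of the $z_i$ changes $Y$ by
at most $2R/N$. By McDiarmid's bounded differences inequality, $Y$ exceeds its mean
by $N^{-1/2d}$ with probability at most $\exp(-N^{1-1/d}/2R^2)$. As $d\ge2$ and
$\ep\le1/16$, this is at most $e^{-N^{1/4}}$ for $N$ large.\qed

\end{document}
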